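\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfdelta}{\boldsymbol{\delta}}
\newcommand{\bfeps}{\boldsymbol{\epsilon}}
\newcommand{\bfkappa}{\boldsymbol{\kappa}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\ETF}{\operatorname{ETF}}
\newcommand{\MUETF}{\operatorname{MUETF}}
\newcommand{\abs}[1]{|{#1}|}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
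\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Mutually Unbiased Equiangular Tight Frames Exist in All Large Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equiangular tight frames (ETFs) are optimal packings of lines.
Fickus and Mayo introduced mutually unbiased ETFs, constructed some from relative difference sets, and asked for which $(D,N,M)$ there are $M$ mutually unbiased ETFs of $N$ vectors in $\bbC^D$.
We answer this question when $N$ is large and $D/N$ stays away from $0$ and $1$.
For every $M$ and $\varepsilon>0$, such frames exist for all sufficiently large $N$ and every integer $D$ between $\varepsilon N$ and $(1-\varepsilon)N$.
No arithmetic condition is needed.
\end{abstract}

\section{Introduction}

Among any $N>D$ unit vectors in $\bbC^D$, some two have an inner product whose squared modulus is at least $\frac{N-D}{D(N-1)}$~\cite{Welch74}.
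The systems for which no pair exceeds this value are the \textit{equiangular tight frames}, denoted $\ETF(D,N)$~\cite{StrohmerH03}.
They are optimal packings in projective space, and are used in communication, compressed sensing and quantum information theory.

The central problem about ETFs is that of existence.
Most constructions in the survey~\cite{FickusM16} start from a combinatorial design, such as a difference set~\cite{XiaZG05} or a Steiner system~\cite{GoethalsS70,FickusMT12}, and inherit its divisibility conditions.
The same is true of the families obtained from group divisible designs~\cite{FickusJ19}.
For recent progress on the case $N=2D$ see~\cite{FallonI,Glazyrin26}, and for a recent nonexistence result with $N$ near $D^2$ see~\cite{FickusJM26}.

Fickus and Mayo~\cite{FickusMayo} considered a more demanding object.
An $\MUETF(D,N,M)$ consists of $M$ ETFs of $N$ vectors in $\bbC^D$ that are \textit{mutually unbiased}: vectors from different frames have inner products of squared modulus $\frac1D$.
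When $N=D$ these are mutually unbiased bases (MUBs).
They proved that $M\leq\frac{D^2-1}{N-1}$, constructed an $\MUETF(Q^{J-1},\frac{Q^J-1}{Q-1},Q-1)$ for each prime power $Q$ and $J\geq2$, and used these to build new ETFs.
In that family, $M$ is large only when $N/D$ is close to $1$.
Their paper ends by asking for which $(D,N,M)$ an MUETF exists.
We prove the following.

\begin{theorem}
\label{thm.main}
For every $M\geq1$ and $\varepsilon>0$ there is an $N_0$ such that a complex $\MUETF(D,N,M)$ exists whenever
\begin{equation*}
N\geq N_0,\qquad \varepsilon N\leq D\leq(1-\varepsilon)N.
\end{equation*}
\end{theorem}

For example, for every large $D$ there are a hundred mutually unbiased $\ETF(D,2D)$, and also a hundred mutually unbiased $\ETF(D,3D+1)$.
Theorem~3 of~\cite{FickusMayo} combines an $\ETF(D_1,N_1)$ with an $\MUETF(D_2,N_2,N_1)$ whose parameters satisfy the equation below.
Theorem~\ref{thm.main} supplies the second ingredient for every choice of the first, with no prime power hypothesis:

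\begin{corollary}
Suppose an $\ETF(D_1,N_1)$ exists with $1<D_1<N_1$.
For all sufficiently large $D_2$, $N_2$ with
$\frac{N_2-D_2}{N_2-1}=\frac{N_1-D_1}{D_1(N_1-1)}$,
there is an $\ETF(D_1D_2,N_1N_2)$ that is a union of $N_1$ subsequences, each an $\ETF(D_2,N_2)$ for its span.
\end{corollary}

Our proof draws on several known ideas.
Spreading sparse frames with Hadamard matrices goes back to Steiner ETFs~\cite{GoethalsS70,FickusMT12} and to the MUBs of Wocjan and Beth~\cite{WocjanB05}; see~\cite{CardenesT26} for recent Hadamard-based constructions of MUBs.
Adding a real and an imaginary matrix of constant modulus is a familiar source of complex Hadamard matrices~\cite{MunemasaW92}.
Carrying a fractional remainder along a chain is the idea of Spectral Tetris~\cite{CasazzaFMWZ11}.
Turning a correct count into an exact design by a blow-up is due to Wilson~\cite{Wilson75}.

Section~\ref{sec.background} gives the plan of the proof and some tools.
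Section~\ref{sec.flat} reduces equiangularity to a counting condition, and Section~\ref{sec.bulk} constructs frames whose inner products can be tuned one at a time.
Section~\ref{sec.seed} accounts for the exact values of $N$ and $D$.
Section~\ref{sec.proof} solves the counting problem and proves Theorem~\ref{thm.main}.

\section{Background}
\label{sec.background}

\subsection{Parseval frames and the plan of the proof}

Inner products are conjugate-linear in the first argument, and Hadamard matrices are real.
Vectors $\{\bfg\}$ form a \textit{Parseval frame} if their frame operator $\sum\bfg\bfg^*$ is $\bfI$.
Their squared norms then sum to the dimension.
Mixing some of them by an orthogonal matrix preserves the frame operator.
The \textit{mass} of an inner product is its squared modulus.
Two numbers $a,b$ are \textit{in quadrature} if $\operatorname{Re}(a\bar b)=0$, in which case $\abs{\pm a\pm b}^2=\abs a^2+\abs b^2$.

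Fix $M\geq2$ and $\varepsilon<\frac12$.
Throughout, $N$ is large and implied constants depend only on $M$ and $\varepsilon$.
Let
\begin{equation*}
\gamma=\tfrac DN,\quad
b_0^2=\tfrac{\gamma(1-\gamma)}{N-1},\quad
b_1^2=\tfrac\gamma N,\quad
\gamma'=\gamma-b_0.
\end{equation*}
We need $M$ Parseval frames for one space, each having $N$ vectors of squared norm $\gamma$, whose inner products have modulus $b_0$ within a frame and $b_1$ between frames.
Whenever two frames $i,j$ are under discussion, we put $k=0$ if $i=j$ and $k=1$ otherwise.

Each frame will consist of $u$ \textit{special vectors} and $v$ \textit{types}.
Each type consists of $w$ \textit{groups} of $m$ vectors, so with $s=wm$ we have $N=u+vs$.
Types of different frames are regarded as different.
The $s$ vectors of a type are mixtures of $s$ mutually orthogonal vectors called \textit{atoms}.
A \textit{bulk} atom is spread over one group, and a \textit{seed} atom over the whole type, by a column of a Hadamard matrix.
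An inner product of two frame vectors is then a signed sum of scaled inner products of atoms.
We arrange that, for vectors of different types, this sum has at most two terms, which are in quadrature and have the correct total mass.

\subsection{Quoted results}

We use three published results.
\begin{itemize}
\item[(H)] There is an absolute constant $C$ such that a Hadamard matrix of order $2^to$ exists whenever $o$ is odd and $2^t\geq Co^{2/3}$~\cite{Craigen95}.
\item[(U)] For fixed $n$ and every sufficiently large order $t$ of a Hadamard matrix, $\bbR^{t^2}$ contains $n$ MUBs. This combines~\cite{WocjanB05} with the theorem of~\cite{ChowlaES60} on orthogonal Latin squares.
\item[(S)] If one real sequence majorizes another, some real symmetric matrix has the first as its spectrum and the second as its diagonal~\cite{Horn54}.
\end{itemize}

\subsection{Three lemmas}

\begin{lemma}
\label{lem.chain}
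Divide a sequence of numbers $a_t\in[\frac\varepsilon2,1-\frac\varepsilon2]$ into consecutive blocks of length at least $12/\varepsilon^2$.
Attach to some blocks distinct members $\bfd$ of an orthonormal set, each with a number $y_\bfd\in[0,1]$.
This set can be enlarged by new orthonormal vectors, the last being $\bfd_*$, so that its real span contains vectors $\bfc_t$ with $\norm{\bfc_t}^2=a_t$ and the following properties.
Their frame operator is diagonal, with entry $y_\bfd$ at $\bfd$, some entry $\varphi\in[0,1)$ at $\bfd_*$, and entry $1$ at the other new vectors.
Only the block attached to $\bfd$ has components along $\bfd$, and only the last block has components along $\bfd_*$.
Blocks that are neither equal nor consecutive are orthogonal.
\end{lemma}

\begin{proof}
Treat the blocks in order.
Let $y$ be the amount by which the frame operator so far falls short of $1$ at the most recent new vector, and let $y'=y_\bfd$; either is $0$ if not applicable.
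Write the sum of the block as $y+y'+n+\varphi$ with $n\in\bbZ$ and $\varphi\in[0,1)$.
The length condition gives $(n+1)\frac\varepsilon2\geq1$ and $(n+2)\frac\varepsilon2\geq2$, and shows that the block has at least $n+3$ terms.
So any $n+1$ or $n+2$ of its terms sum to at most $n$, and the sequence consisting of $n$ ones, $y$, $y'$, $\varphi$ and zeros majorizes the block.
By (S) the block can be realized with a diagonal frame operator having these entries.
Put the ones and $\varphi$ on new vectors.
\end{proof}

\begin{lemma}
\label{lem.nodes}
If $-1<\rho<1$ and $n'\geq2u$, there are unimodular $z_1,\dotsc,z_{n'}$ with $\sum_tz_t^l=\rho$ for $1\leq l<u$.
\end{lemma}

\begin{proof}
Let $F$ be the Taylor polynomial of $(1-z)^\rho$ of degree $u-1$.
It has no zero in the closed unit disk.
For $\rho\geq0$, the moduli of its nonconstant coefficients sum to less than $1$.
For $\rho<0$, its coefficients are positive and strictly decreasing, so the Enestr\"om--Kakeya theorem applies.
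Thus $z^{n'}F(1/z)/F(z)$ is a Blaschke product of degree $n'$, and
$F(z)+z^{n'}F(1/z)=\prod_t(1-z_tz)$
with every $\abs{z_t}=1$.
This polynomial agrees with $(1-z)^\rho$ modulo $z^u$.
Compare logarithms.
\end{proof}

Certain pairs of types will be called \textit{exceptional}.
These include all pairs $\{\alpha,\alpha\}$, and each type will lie in at most $v^{0.95}$ of them.

\begin{lemma}
\label{lem.greedy}
Consider a list of tasks, each containing $O(1)$ given types and requesting $O(1)$ new types in specified frames.
Suppose each type is given in $O(\lambda v)$ tasks, where $\lambda\geq1$.
The new types can be chosen so that none forms an exceptional pair with another type of its task, each pair of types arises in this way $O(\lambda)$ times, and each type is chosen $O(\lambda v)$ times.
\end{lemma}

\begin{proof}
There are $O(\lambda v^2)$ tasks.
Choose greedily, never using a type already chosen $C\lambda v$ times or creating a pair already created $C'\lambda$ times.
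For large $C$, the first rule excludes at most $v/4$ types.
It also ensures that each type lies in $O(\lambda v)$ created pairs, counted with multiplicity.
So for large $C'$ the second rule excludes at most $v/4$ types.
Exceptional pairs exclude $o(v)$ more.
\end{proof}

\section{Flattening}
\label{sec.flat}

Consider a finite set of atoms divided into \textit{rows}, together with a graph on the rows of maximum degree at most $\Delta$.
Assume that each row consists of at most $p$ mutually orthogonal atoms, where $p>\Delta$ is a power of $2$, and that distinct nonadjacent rows are orthogonal.
Call two distinct rows \textit{near} if their distance is at most $2$.
Give each atom a type, so that near rows have no type in common.

An \textit{edge} is a pair of atoms with nonzero inner product, which is its \textit{value}.
A \textit{bundle} on a pair of types is either one edge, or two edges in quadrature, joining those types.

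Let $\calN$ be a finite set of positive integers containing $1$, and let $\Pi$ be their product.
Assume that $\bbR^\nu$ has $\Delta+3$ MUBs for each $\nu\in\calN\setminus\{1\}$.
For a power $q$ of $4$ that is large in terms of $p$ and $\calN$, put
\begin{equation}
\label{eq.flat parameters}
K=\lceil\log q\rceil^2,\quad E=(q\Pi)^{K-1},\quad w=pq\Pi E,\quad L=p\Pi w.
\end{equation}

\begin{lemma}
\label{lem.flat}
Suppose the edges on each pair of distinct types are partitioned into bundles, each with a \emph{width} in $\calN$, and that these widths sum to $q$.
Then we can choose an orthonormal basis $\{\bfx\}$ of $\bbR^L$ for each atom $\bfg$, and distribute the vectors $\bfg\otimes\bfx$ among $w$ groups for each type, so that:
\begin{enumerate}
\item[(a)] Each atom puts $p\Pi$ vectors in each group of its type.
\item[(b)] For any two groups of different types, there is a bundle on those types, of width $\nu$ say, such that the nonzero inner products between the groups are its one or two values multiplied by $\pm(\nu E)^{-1/2}$.
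\item[(c)] $\bbR^L$ has an orthonormal basis $\{\bfy\}$ with this property: for each $\bfy$, each $\bfg$ and each group of its type, exactly one of the $\bfg\otimes\bfx$ in that group has $\ip{\bfy}{\bfx}\neq0$, and there $\ip{\bfy}{\bfx}=\pm w^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properly color the rows with $\Delta+1$ colors, regarded as elements of $\bbF_p$.
Give the atoms of each row distinct offsets in $\bbF_p$.
Take $\Pi$ orthogonal copies of the system for each $(x,y)\in\bbF_p^2$.
In these copies, an atom of type $\alpha$, color $t$ and offset $o$ receives the \textit{subtype} $(\alpha,x+ty+o)$.
Now the neighbors of any atom have distinct subtypes.
Every original edge occurs exactly $\Pi$ times on each pair of subtypes of its two types, so the same can be said of every bundle.

Let $A=\bbZ_q\times\prod_{\nu\in\calN}\bbZ_\nu$, and fix a pair of subtypes.
Give each original bundle of width $\nu$ its own $\nu$ values of the first coordinate.
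The corresponding part of $A$ splits into $\Pi$ cosets of $\bbZ_\nu$, one for each copy of the bundle.
These cosets partition $A$.

The groups of each subtype are indexed by $A^K$.
For each ordered pair $(\alpha,\beta)$ of subtypes we choose a map $\phi_{\alpha\beta}:A^K\to A$.
We require that for each atom of subtype $\alpha$, the maps belonging to its neighbors' subtypes be jointly equidistributed.
To arrange this, say that $\beta$ and $\beta'$ conflict if both occur among the neighbors of one such atom.
Each pair of subtypes carries $O(q)$ edges, so the conflict graph can be colored with $O(q)$ colors.
Give each color a uniformly random subset of $\{1,\dotsc,K\}$.
Atoms have at most $\Delta p$ neighbors, and a union bound shows that with positive probability none of these subsets is covered by $\Delta p$ others.
Let $\phi_{\alpha\beta}$ be the sum of the coordinates in the subset of $\beta$.
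Each of the relevant maps then has a coordinate that the others omit, which gives equidistribution.

Next color the edges with colors from $\{1,\dotsc,K\}$ so that edges that meet, or are joined by an edge, get different colors.
Write $\bbR^{A^K}$ as a tensor product of factors $\bbR^q$ and $\bbR^\nu$, one of each for every edge color.
In each nontrivial factor fix $\Delta+3$ MUBs: one for each row color, a \textit{common} one and a \textit{spare} one.
An atom uses the basis of its row color in every factor, with one exception.
The ends of an edge of color $t$ and width $\nu$ use the common basis in all factors of color $t$ other than $\bbR^\nu$.

Tensor each atom with the resulting product basis, which is indexed by $A^K$.
The two ends of the edge just described use the same basis in the stated factors, and unbiased bases in all others.
So their vectors with indices $a,a'\in A^K$ are orthogonal unless $a_t-a'_t\in\bbZ_\nu$.
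In that case the inner product is $\pm(\nu E)^{-1/2}$ times the value of the edge.

Order the subtypes.
For each atom of subtype $\alpha$, choose a bijection between its indices and the groups of $\alpha$, subject to the following condition.
For each of its edges, of color $t$ and leading to subtype $\beta$, the coordinate $a_t$ must equal $\phi_{\alpha\beta}(\text{group})-o$.
Here $o$ represents the coset of the edge's bundle if $\alpha<\beta$, and $o=0$ otherwise.
Such a bijection exists by equidistribution.
For $\alpha<\beta$, the edge now joins groups $g,g'$ exactly when $\phi_{\alpha\beta}(g)-\phi_{\beta\alpha}(g')$ lies in that coset.
This proves (a) and (b).
For (c), use the spare basis in every factor, and mix the $p$ values of $x$ by a Hadamard matrix.
\end{proof}

Suppose $\tau_k=Em^2b_k^2$ and every bundle of width $\nu$ has total mass $\nu\tau_k$.
After each group is mixed by a Hadamard matrix of order $m$, Lemma~\ref{lem.flat} gives inner products of modulus $b_k$.
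So our goal is to put mass exactly $q\tau_k$ on each pair of types, and to pair up the edges so that each bundle has its mass in
\begin{equation*}
\Lambda_k:=\tau_k\calN.
\end{equation*}

\section{Frames with Tunable Inner Products}
\label{sec.bulk}

\subsection{Sites}

Let $h\geq4/\varepsilon$ and $B\geq12/\varepsilon^2$ be powers of $2$, and put
\begin{equation*}
\Delta=12MhB,\quad H=8h^2,\quad J=2H,\quad c_0=(2h)^{-2}.
\end{equation*}
The number $\gamma''=(\gamma'-\frac1{2h})/(1-\frac1h)$ lies in $[\frac\varepsilon2,1-\frac\varepsilon2]$.
Lemma~\ref{lem.chain}, with block lengths in $[B,2B)$ and nothing attached, gives vectors $\bfc_\sigma$ of squared norm $\gamma''$, indexed by $S$ \textit{sites} $\sigma$.

Split $\{1,\dotsc,2h\}$ into two \textit{halves} of size $h$.
Let $\bfdelta_a^\circ\in\bbR^{2h}$ be the projection of the standard basis vector $\bfdelta_a$ onto the space $V$ of vectors that sum to zero on each half.
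Let $\{\bfz_\sigma\}$ be orthonormal.
For each frame $j$, site $\sigma$, $a\leq2h$ and $x\in\{0,1\}^\ell$, define the atom
\begin{equation}
\label{eq.bulk}
\bigl((2h)^{-\frac12}\bfz_\sigma\otimes\bfU_{j,\sigma,a}\bfdelta_x\bigr)\oplus\bigl(\bfc_\sigma\otimes\bfdelta_a^\circ\otimes\bfdelta_x\bigr).
\end{equation}
Here $\bfU_{j,\sigma,a}$ is unitary and depends on $a$ only through its half.

Each atom has squared norm $\gamma'$.
The $\bfdelta_a^\circ$ sum to zero on each half, so the two summands contribute no cross terms to the frame operator.
Hence for every $j$ that operator is $\bfI$, except that it is $\varphi\bfI$ on $\bfd_*\otimes V\otimes\bbC^{2^\ell}$.
The atoms with given $(j,\sigma,a)$ form a row.
Declare rows adjacent if their sites lie in equal or consecutive blocks; the degree is at most $\Delta$.

At each site, some halves of some frames are \textit{twisted} by a matrix $\bfU_\sigma$, and the others use $\bfI$.
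A site with no twisted half is \textit{idle}.
Given a \textit{list} $\xi_1,\dotsc,\xi_{\ell-1}\in\bbC$ with $\sum\abs{\xi_t}^2\leq c_0$, let $\xi_\ell=(c_0-\sum_{t<\ell}\abs{\xi_t}^2)^{1/2}$ and
\begin{equation*}
\bfU_\sigma=2h\sum_{t=1}^\ell
\left[\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right]^{\otimes(t-1)}\otimes
\left[\begin{smallmatrix}0&\xi_t\\\bar\xi_t&0\end{smallmatrix}\right]\otimes\bfI.
\end{equation*}
The summands are self-adjoint and anticommute, so $\bfU_\sigma$ is a self-adjoint unitary.

Consider two rows at the same site, exactly one of them twisted.
Atom $x$ of either row and atom $x'$ of the other are joined by a \textit{leg of class $t$} when $x$ and $x'$ differ only in bit $t$.
Its value is $\pm\xi_t$ when read from the end whose bit $t$ is $0$.
All other edges have $x=x'$, are real, and depend on neither $x$ nor the list.

\subsection{Devices}

Changing a list changes many legs.
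The next lemma cancels all of them except those between two chosen types.
Assume $\tau_0\leq\tau_1$.

\begin{lemma}
\label{lem.device}
Fix frames $i,j$.
For $t<\ell$ let $\lambda_t\in\Lambda_k\cup\{0\}$ and $\lambda'_t\in\Lambda_1\cup\{0\}$, with $\lambda_t\leq\lambda'_t$ and $\sum\lambda'_t\leq c_0$.
For any list with $\abs{\xi_t}^2\leq\lambda_t$ there is a \emph{device}: a set of twisted sites, whose number depends only on $h$ and $k$, and whose rows are labeled by symbols.
Each symbol belongs to one frame and occurs at most once per site.
Two symbols, $\bfa$ in frame $i$ and $\bfb$ in frame $j$, are distinguished, and:
\begin{enumerate}
\item[(a)] The legs joining $\bfa$ to $\bfb$ are $H$ copies of the legs between two rows twisted apart by the given list.
\item[(b)] All other legs of class $t<\ell$ are matched in quadrature. Matched legs join the same symbols and the same indices $x,x'$. Their total mass is $\lambda_t$ or $\lambda'_t$, independently of the list. If nonzero, it lies in $\Lambda_0$ for legs within a frame and in $\Lambda_1$ otherwise.
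\item[(c)] The legs of class $\ell$ are real and depend on the list only through $\sum_{t<\ell}\abs{\xi_t}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \textit{complement} of a list with respect to $(\lambda_t)$ has entries of mass $\lambda_t-\abs{\xi_t}^2$, in quadrature with $\xi_t$.
If $i=j$, let $X,X'$ be the two halves of frame $i$.
Otherwise let them be all the rows of frames $i$ and $j$ at a site.
Put $d=\abs X$.

Given a list, take three identically labeled sites.
Twist $X$ by the list at the first, and $X'$ by the list at the second.
At the third, twist $X\cup X'$ by the complement with respect to $(\lambda'_t)$.
Legs with an end outside $X\cup X'$ join different frames, and are matched between the third site and one of the others.
What remains is two copies of the legs on $X\times X'$.

Let $A_0$ be a set of $d$ symbols of frame $i$, and let $A_r$ be $A_0$ with its $r$th symbol replaced by $\bfa$.
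As formal sums, $\sum_{r=1}^dA_r-(d-1)A_0=d\,\bfa$.
Define $B_r$ in the same way from $\bfb$ and $d$ further symbols, and expand
\begin{equation*}
\Bigl(\sum_rA_r-(d-1)A_0\Bigr)\times\Bigl(\sum_rB_r-(d-1)B_0\Bigr)=d^2\,\bfa\times\bfb.
\end{equation*}
For each term, with multiplicity, take a triple of sites as above, with $X,X'$ labeled by the two sets.
Use the given list for positive terms, and its complement with respect to $(\lambda_t)$ for negative terms.
The pair $\bfa\times\bfb$ occurs only in positive terms.
Every other pair of symbols occurs equally often with each sign, so its legs can be matched.
This leaves $2d^2$ copies on $\bfa\times\bfb$.
That number is $H$ if $i\neq j$; if $i=j$, repeat the construction four times.
\end{proof}

All devices between two given frames have the same even number of rows labeled $\bfa$, and equally many labeled $\bfb$.
They also have the same total mass between $\bfa$ and $\bfb$, since the masses $\abs{\xi_1}^2,\dotsc,\abs{\xi_\ell}^2$ sum to $c_0$.

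To \textit{place} a device at $(\alpha,\alpha';\beta,\beta')$, give the atoms labeled $\bfa$ type $\alpha$ if $x_1=0$ and type $\alpha'$ if $x_1=1$.
Give those labeled $\bfb$ type $\beta$ if $x_1=1$ and type $\beta'$ if $x_1=0$.
Every other symbol will receive a single type.
The class-$1$ legs between $\bfa$ and $\bfb$ then consist of $H2^{\ell-1}$ edges of value $\pm\xi_1$ on $(\alpha,\beta)$, and equally many of value $\pm\bar\xi_1$ on $(\alpha',\beta')$.
All other edges between $\bfa$ and $\bfb$ lie on $(\alpha,\beta')$ or $(\alpha',\beta)$.

\section{The Seed}
\label{sec.seed}

\subsection{Parameters}
\label{sec.parameters}

Let $c=\varepsilon c_0/8$.
Let $n_1$ be an integer that is large in terms of $M,h,B$ alone, as required in Section~\ref{sec.bundling}, and put $\eta=c/(3n_1)$.
Ratios of consecutive Hadamard orders of the form $2^a12^b$ tend to $1$.
So by (U) we can choose $\tau_*\in(0,\eta]$ and a set $\calN$ as in Section~\ref{sec.flat}, whose members other than $1$ are squares of Hadamard orders, with this property:
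\begin{equation}
\label{eq.net}
\begin{gathered}
\text{if }\tfrac\varepsilon2\tau_*\leq\tau\leq\tau_*\text{, then }\tau\calN\text{ meets every}\\
\text{closed interval of length }\eta\text{ in }[0,2].
\end{gathered}
\end{equation}
Put $n_2=\lceil2c/(\varepsilon\tau_*)\rceil$ and $\ell=n_1+n_2+3$.
Let $p>\max\{2^\ell,\Delta\}$ be a power of $2$, and let $P=2^{aM}\geq8M/\varepsilon$ with $a\geq4$.
All of these are constants.

Let $q$ be the least power of $4$ exceeding $\log^{10}N$, and define $K,E,w,L$ by~\eqref{eq.flat parameters}.
Let $R$ be the least power of $4$ exceeding $(8w/\varepsilon)^2$, and put $r=2^{\ell+1}hJp\Pi R$.
These numbers are all $N^{o(1)}$.
We claim that $N=u+vwm$, where
\begin{equation}
\label{eq.parameters}
\begin{gathered}
N^{0.46}\leq u\leq2N^{0.46},\quad 4BP\mid v,\quad r\mid m,\\
m/R\text{ is a Hadamard order},\quad \tfrac12\tau_*\leq\tau_1\leq\tau_*.
\end{gathered}
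\end{equation}

To see this, put $\Omega=4BPwr$ and $\theta=\lceil4E\gamma/(3\tau_*)\rceil$.
By (H), there is a multiple $\Omega'=N^{1/5+o(1)}$ of $\Omega$ such that $m/R$ is a Hadamard order for every multiple $m\leq\sqrt N$ of $\Omega'$.
Let $y$ be the least multiple of $\Omega$ exceeding $2\sqrt{\theta N}$, and set
\begin{equation*}
u(m)=N-m(y-\theta m)=\theta(m-\tfrac y{2\theta})^2-(\tfrac{y^2}{4\theta}-N).
\end{equation*}
The last parenthesis is positive and at most $N^{1/2+o(1)}$.
Take the least multiple $m\geq\frac y{2\theta}$ of $\Omega'$ with $u(m)\geq N^{0.46}$.
Then $m-\frac y{2\theta}\leq N^{1/4+o(1)}$, so the last step increased $u(m)$ by at most $N^{0.45+o(1)}$.
Also $m^2\sim N/\theta$, so $\tau_1\sim\frac34\tau_*$.
Taking $u=u(m)$ and $v=(y-\theta m)/w$ proves the claim.

It follows that $\frac\varepsilon2\tau_*\leq\tau_0\leq\tau_1$, that $v=N^{1/2-o(1)}$, that $ub_k\to0$, and that $sb_k\to\infty$ with $sb_k\leq w$.
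Put
\begin{equation*}
\varrho=\tfrac{m-r}{2^\ell Jp\Pi},\qquad S=\tfrac{v\varrho}{2h},\qquad Q=\tfrac S{v^2}.
\end{equation*}
Then $\varrho$ and $S$ are integers, and $Q=\Theta(q)$.
The bulk will consist of $J$ orthogonal \textit{repetitions} of~\eqref{eq.bulk}, with $\varrho2^\ell$ atoms of each type in each repetition, flattened by Lemma~\ref{lem.flat}.
This gives $m-r$ bulk atoms per group.

It remains to provide the special vectors and $wr$ seed atoms per type.
One seed atom of each type is its \textit{main} atom, and the rest are \textit{extra} atoms.

\subsection{Special vectors and main atoms}

Divide the types of each frame into $n=v/P$ \textit{leaves}, each indexed by $(\bbF_2^a)^M$.
Put $\mu_k=Psb_k^2$ and
\begin{equation*}
\rho_0=n-\gamma'(1-\gamma')/\mu_0,\qquad \rho_1=n-\gamma'/\mu_1.
\end{equation*}
Since $nPs=N-u$ and $sb_k\to\infty$, both are $o(1)$.
Write $n=n'+Gu$ with $2u\leq n'<3u$.
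Split the leaves into a set $X$ of size $n'$ and sets $C_f$ of size $G$, for $f\in\bbZ_u$.
Number the leaves of each $C_f$ by $t=1,\dotsc,G$.

For $k=0,1$, give the leaves $l\in X$ the numbers $z_{k,l}$ of Lemma~\ref{lem.nodes} with $\rho=\rho_k$.
Let $\hat z_{k,l}$ be the unitary discrete Fourier transform of $(z_{k,l}^x)_{x=0}^{u-1}$.
The $u$ vectors $(\hat z_{k,l}(f))_{l\in X}$ are orthogonal, with squared norms
\begin{equation*}
\theta_{k,0}=n'+(u-1)\rho_k,\qquad \theta_{k,f}=n'-\rho_k\quad(f\neq0).
\end{equation*}

Put $\gamma_0=\gamma'+ub_0$, and $\gamma_f=\gamma'$ for $f\neq0$.
Take mutually orthogonal spaces $Z_{j,f}$ of step functions on $[0,1]$, to be specified shortly, and a unit vector $\bfkappa$ orthogonal to them all.
Let $\bfeps_{j,f}\in Z_{j,f}$ be the constant $\sqrt{\gamma'}$ for $f\neq0$.
Let $\bfeps_{j,0}$ be $\sqrt{ub_1}\,\bfkappa$ plus the constant $\sqrt{\gamma_0-ub_1}\in Z_{j,0}$.
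The special vectors are
\begin{equation*}
\bfe_{j,x}=u^{-\frac12}\sum_{f\in\bbZ_u}e^{-2\pi\rmi fx/u}\bfeps_{j,f},\qquad 0\leq x<u.
\end{equation*}
They have squared norm $\gamma$, and their inner products are $b_0$ within a frame and $b_1$ between frames.

We cut $[0,1]$ into consecutive intervals numbered $0,\dotsc,G$ in two ways, one used by frame $j$ and one by the other frames.
The space $Z_{j,f}$ consists of the step functions on the common refinement.

\emph{The partition used by frame $j$.}
Let $\bfp_t$ be the restriction of $\bfeps_{j,f}$ to interval $t$; when $f=0$, include the $\bfkappa$ term in $\bfp_1$.
Choose the intervals so that
\begin{equation*}
(1-\gamma_f)\norm{\bfp_0}^2=\mu_0\theta_{0,f},\qquad (1-\gamma_f)\norm{\bfp_t}^2=u\mu_0\quad(t\geq1).
\end{equation*}
This is possible because the right-hand sides sum to $\gamma_f(1-\gamma_f)$.
For $f\neq0$ that is the definition of $\rho_0$.
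For $f=0$ it is the identity
\begin{equation*}
u(N-u)b_0^2-(u-1)\gamma'(1-\gamma')=\gamma_0(1-\gamma_0).
\end{equation*}
Now take three families of vectors.
\begin{enumerate}
\item[(i)] The \textit{contact vectors} $\sqrt{1-\gamma_f}\,\bfp_t/\norm{\bfp_t}$.
\item[(ii)] For $0\leq t<G$, $\rmi\sqrt{\gamma_f}$ times a real unit vector that lies in the span of $\bfp_t$ and $\sum_{t'>t}\bfp_{t'}$ and is orthogonal to their sum.
\item[(iii)] A real orthonormal basis for the orthogonal complement of the $\bfp_t$ in $Z_{j,f}$, or in $Z_{j,0}\oplus\bbC\bfkappa$ if $f=0$. Each member is supported on one interval. Only one involves $\bfkappa$, and it is a combination of $\bfkappa$ and the indicator of interval $1$.
\end{enumerate}
Together with $\bfeps_{j,f}$, these form a Parseval frame for that space.
Those in (ii) and (iii) are orthogonal to the special vectors of frame $j$.
Exactly four of the listed vectors involve $\bfkappa$: the contact vector with $t=1$, two from (ii) and one from (iii).
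Their $\bfkappa$-components $\kappa_1,\dotsc,\kappa_4$ do not depend on the second partition, and $\sum\abs{\kappa_t}^2=1-ub_1$.
Set $\kappa_t=0$ for $t>4$, and for all $t$ when $f\neq0$.

\emph{The partition used by the other frames.}
Let $\bfp'_t$ be the restriction to interval $t$ of the $Z_{j,f}$-component of $\bfeps_{j,f}$, where now
\begin{equation*}
\norm{\bfp'_0}^2=\mu_1\theta_{1,f},\qquad \norm{\bfp'_t}^2=u(\mu_1-b_1\abs{\kappa_t}^2)\quad(t\geq1).
\end{equation*}
These are positive since $sb_1\to\infty$.
They sum to $\gamma'$ if $f\neq0$, and otherwise to
\begin{equation*}
u(N-u)b_1^2-(u-1)\gamma'-ub_1(1-ub_1)=\gamma_0-ub_1,
\end{equation*}
as required.
The contact vectors are now the unit vectors $\bfp'_t/\norm{\bfp'_t}$, multiplied by $\rmi$ when $\kappa_t$ is real and nonzero.
Complete them to an orthonormal basis of $Z_{j,f}$ by vectors that are each supported on one interval.

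\emph{Distribution among the leaves.}
In both cases, put the contact vector with index $t\geq1$ on leaf $t$ of $C_f$.
Replace the $u$ contact vectors $\bfx_f$ with index $0$ by the $n'$ vectors
\begin{equation*}
\sum_f\theta_{k,f}^{-1/2}\hat z_{k,l}(f)\,\bfx_f,\qquad l\in X,
\end{equation*}
which have the same frame operator, and put each on its leaf $l$.
The remaining vectors for a given $f$ number at most $2G+1$.
Put them on the leaves of $C_f$, at most three to a leaf, with the vector having $\bfkappa$-component $\kappa_t$ on leaf $t$ of $C_0$.

Each leaf of frame $i$ now holds at most four vectors for each $j$.
Index these by the characters of $(\bbF_2^a)^M$ that read the first four bits of block $j$.
Do this in the same way for all $j=i$, and in the same way for all $j\neq i$, using the zero vector where needed.
To each of the other $P-4M$ characters $\chi$ on leaf $l$, assign $\sqrt{y_l}\,\bfd_{l,\chi}$.
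Here the $\bfd_{l,\chi}$ are new orthonormal vectors shared by all frames, and $y_l\in[0,1]$ makes the squared norms on the leaf sum to $P\gamma'$.
Finally, mix the $P$ vectors of each leaf by the normalized character table.
The results are the main atoms.
They have the following properties.

\emph{Norms.}
Distinct vectors on one leaf have zero or purely imaginary inner products.
So every main atom has squared norm $\gamma'$.

\emph{Inner products with special vectors.}
Fix $j$ and a leaf of frame $i$.
Only the contact vector for $j$ and, if $i\neq j$, one vector involving $\bfkappa$ can be nonorthogonal to $\bfe_{j,x}$.
Their inner products with $\bfe_{j,x}$ are in quadrature and have total mass $\mu_k$.
So each main atom has an inner product of mass $sb_k^2$ with each special vector.

\emph{Sparsity.}
In both partitions, interval $0$ has length $(1+o(1))n'/n$ and the others have length $(1+o(1))u/n$.
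So for each $f$, only $O(1)$ of our vectors in $Z_{j,f}\oplus\bbC\bfkappa$ meet either interval $0$.
Hence each main atom is orthogonal to all but $O(u+G)=O(v^{0.93})$ main atoms.

\emph{Symmetry.}
Interchanging frames $i$ and $j$ is induced by a unitary that permutes the spaces $Z_{\cdot,f}$ and the vectors $\bfd_{l,\chi}$.
It maps main atoms to main atoms.
So the nonreal inner products between the main atoms of frames $i$ and $j$ come in conjugate pairs.

\subsection{Extra atoms}

Identify $\{1,\dotsc,R\}$ with $\bbF_2^{\log_2R}$, and let $\mathsf f(y_1,y_2)=(-1)^{y_1\cdot y_2}$, where $y_1,y_2$ are the two halves of the argument.
The matrix $\mathbf T=[\mathsf f(y+y')]$ has diagonal entries $1$.
The characters are its eigenvectors, with eigenvalues $\pm\sqrt R$.

Arrange the extra atoms of a frame in $wr-1$ \textit{layers} of $v$ atoms each.
Each type will receive one atom from each layer.
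For each character, one layer has squared norms $\gamma'\pm sb_0R^{-1/2}$, with the sign of its eigenvalue.
The other layers have squared norms $\gamma'$.
All these numbers lie in $[\frac\varepsilon2,1-\frac\varepsilon2]$.

List the layers consecutively and apply Lemma~\ref{lem.chain} with blocks of length $B$, using the same vectors in every frame.
Attach to distinct blocks the following vectors.
\begin{itemize}
\item Each $\bfd_{l,\chi}$, with the number $1-y_l$.
\item For each of the $J$ repetitions, each $\bfd_*\otimes\bfe\otimes\bfdelta_x\otimes\bfy$, with the number $1-\varphi$. Here $\bfd_*$ and $\varphi$ come from the bulk, $\bfe$ ranges over a real orthonormal basis of $V$, and $\bfy$ ranges over the basis in Lemma~\ref{lem.flat}(c). There are $N^{o(1)}$ of these, and we attach them all within one layer.
\end{itemize}
The frame operator of the bulk, seed and special vectors of any one frame is now the identity, except for an entry in $[0,1)$ at the last new vector.
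Its trace is $N\gamma=D$, so that entry is $0$ and the vector can be discarded.
We thus have $M$ Parseval frames for a space of dimension $D$, however the bulk sites are twisted.

Consider the edges between seed atoms that involve an extra atom.
They are real, and they form a graph of bounded degree.
We assign types so that any two distinct types are joined by at most one edge between seed atoms, and no type is joined to itself.

Split the leaves into $4B$ equal parts.
The $t$th extra atom in the list will receive a type in part $t\bmod4B$.
Attach each $\bfd_{l,\chi}$ to a block that avoids the part containing $l$; there are far more than enough such blocks.
Then neighbors of an extra atom in its own frame lie in other parts.

Treat the atoms with a given frame, layer and part as one batch, and process the batches in turn.
Forbid an atom to take type $\alpha$ in two situations: if $\alpha$ is already joined to the type of one of its placed neighbors, or if $\alpha$ is the type of a placed atom with which it shares a neighbor in the bounded-degree graph.
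Each atom and each type is involved in at most $v^{0.93}N^{o(1)}$ prohibitions.
So Hall's theorem matches the batch to its part.
The new edges lie on unused pairs of types.
These pairs are distinct, since the neighbors of one atom have distinct types and lie outside the batch's part.

Finally, consider the $O(1)$ rows in the last block of the bulk, whose sites will be idle.
Give them distinct \textit{port} types that are not joined to one another.
Choose the port types also to be different from, and not joined to, the $N^{o(1)}$ types having an extra atom that involves the bulk's $\bfd_*$.

Suppose such an atom has component $\omega$ along $\bfd_*\otimes\bfe\otimes\bfdelta_x\otimes\bfy$.
By Lemma~\ref{lem.flat}(c), it meets one bulk atom in each group of the port type of row $(j,\sigma,a)$.
The inner product is $\pm\zeta w^{-1/2}$, where $\zeta=\omega\ip{\bfc_\sigma}{\bfd_*}\bfe(a)$ is real.

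We now define the exceptional pairs.
They are the pairs $\{\alpha,\alpha\}$, the pairs joined by an edge between seed atoms, and the pairs just described.
Each type lies in at most $v^{0.95}$ of them.
An exceptional pair of distinct types has a \textit{value} $\zeta$ with $\abs\zeta\leq1$, namely the value of that edge or the number above.
Put $\zeta=0$ on nonexceptional pairs, and define
\begin{equation}
\label{eq.target}
\tau(\alpha,\beta)=\tau_k\bigl(1-\abs\zeta^2(sb_k)^{-2}\bigr)\in(0,\tau_k].
\end{equation}

\section{Completing the Seed}
\label{sec.proof}

We must twist and type the atoms~\eqref{eq.bulk} so that Lemma~\ref{lem.flat} applies, with each bundle of width $\nu$ on $\{\alpha,\beta\}$ having mass $\nu\tau(\alpha,\beta)$.
On an exceptional pair, the bundles must be single edges in quadrature with $\zeta$.
Until Section~\ref{sec.bundling} we describe one repetition.
Fix frames $i\leq j$; all steps are carried out for every such choice.

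\subsection{Placing the devices}

We use three kinds of devices.
The first two have $\lambda_1=\tau_k$, $\lambda'_1=\tau_1$ and all other $\lambda_t,\lambda'_t$ equal to $0$.

\emph{Plugs.}
Let $(\alpha,\beta)$ be an ordered exceptional pair of distinct types in frames $i,j$.
Place $q/(JH2^{\ell-1})$ devices at $(\alpha,\alpha';\beta,\beta')$, or half as many if $i=j$.
Each has $\abs{\xi_1}^2=\tau(\alpha,\beta)$, with $\xi_1$ in quadrature with $\zeta$.
Over the $J$ repetitions, these put exactly the required $q$ edges on $\{\alpha,\beta\}$.

Choose $\alpha',\beta'$ for each plug by Lemma~\ref{lem.greedy}, with $\lambda=1$.
The ordered pairs with nonreal values come in conjugate couples, by the symmetry noted above if $i<j$ and by reversal if $i=j$.
Let the plugs of each couple share their choices of $\alpha',\beta'$.
The class-$1$ edges that plugs put on $(\alpha',\beta')$ are then closed under conjugation, up to sign.

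\emph{Valves.}
Identify the types of each frame with $\bbZ_v$.
Let $[\alpha,\beta]$ denote a $v\times v$ matrix unit, and put
\begin{equation*}
C(\alpha,\alpha';\beta,\beta')=[\alpha,\beta]-[\alpha,\beta']-[\alpha',\beta]+[\alpha',\beta'].
\end{equation*}
Call this matrix a \textit{cycle} if its four pairs are nonexceptional.
We claim there is a list of cycles, involving each pair of types $O(\log^2v)$ times among their four types, with the following property.
If $F$ has zero row and column sums and vanishes on exceptional pairs, then $F$ is a combination of the listed cycles with coefficients $O(\max\abs F)$.

Let $T$ be the cyclic shift, and let $A$ be the average of $T^x$ over $0\leq x<v$.
Expanding $x$ in binary gives $I-A=\sum_t(I-T^{2^t})A_t$, where each $A_t$ is substochastic.
So $F=(I-A)F(I-A)^{\mathsf T}$ is a combination of the matrices
\begin{equation*}
Y=C(\alpha,\alpha+2^t;\beta,\beta+2^{t'}),\qquad 2^t,2^{t'}<v,
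\end{equation*}
with coefficients at most $\max\abs F$ in modulus.

For each exceptional $(\alpha,\beta)$ choose $\alpha^\circ,\beta^\circ$ by Lemma~\ref{lem.greedy}.
Replace $[\alpha,\beta]$ everywhere by $[\alpha,\beta^\circ]-[\alpha^\circ,\beta^\circ]+[\alpha^\circ,\beta]$.
This fixes $F$ and preserves row and column sums.
It turns each $Y$ into a matrix $Y'$ supported on at most twelve nonexceptional pairs.
For each $Y'$ choose $\alpha',\beta'$ by Lemma~\ref{lem.greedy}, with $\lambda=\log^2v$.
Since $Y'$ has zero row and column sums,
\begin{equation*}
Y'=\sum_{\alpha,\beta}Y'(\alpha,\beta)\,C(\alpha,\alpha';\beta,\beta').
\end{equation*}
The cycles appearing in these sums prove the claim.

At each listed cycle place $\lceil Q^{2/3}\rceil$ devices, with $\xi_1$ real and $\xi_1^2=\tau_k/2$ for now.
Increasing $\xi_1^2$ by $y$ changes the masses on pairs of types by $H2^{\ell-1}y$ times the cycle.
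It changes nothing else.
Indeed, between any two symbols other than $\bfa,\bfb$, the legs of every class are distributed over pairs of types in the same proportions, and their total mass is fixed.

\emph{Converters.}
These have $\alpha=\alpha'$ and $\beta=\beta'$, and their lists always have total mass $c$.
They have $n_1$ \textit{large} classes, with $\lambda_t\in\Lambda_k\cap[\eta,2\eta]$ and $\lambda'_t\in\Lambda_1\cap[2\eta,3\eta]$.
They also have $n_2+2$ \textit{small} classes, with $\lambda_t=\tau_k$ and $\lambda'_t=\tau_1$.
Here $\sum\lambda'_t\leq2c+2c/\varepsilon\leq c_0$.
The mass that a converter puts on any pair of types does not depend on its list, which we choose last.

Call the rows labeled $\bfa$ or $\bfb$, and the port rows, \textit{prescribed}.
Edges between prescribed rows of plugs and valves put mass $O(Q^{2/3}\log^2v)=o(Q)$ on each nonexceptional pair.
On each such pair place $(1+o(1))c_1Q$ converters.
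Choose the exact number so that the total mass between prescribed rows on the pair is within $O(1)$ of a value depending only on $i,j$.

Here $c_1>0$ depends only on $M,h,B$.
It is small enough that all the device sites can be put at least $20B$ apart, and that far from the last block, with at least half of all sites idle.
Note that any two types are prescribed together in $O(Q)$ devices.

\subsection{Typing the remaining rows}

Regard each idle row outside the last block as a symbol of its own.
Call all symbols other than $\bfa,\bfb$ \textit{free}, with different devices having different free symbols.
Give each free symbol an independent, uniformly random type of its frame.

All devices between two frames have the same number of prescribed rows and the same mass between them.
Summing the last paragraph's estimate over the pairs at a type therefore controls two quantities: the number of prescribed rows of that type, and the mass joining them to prescribed rows of any frame.
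Each is within $O(v)$ of a value depending only on the frames involved.

Every atom outside the last block has total mass $\gamma'$ to any other frame, and $\gamma'(1-\gamma')$ to the rest of its own.
So the same estimate holds for the mass joining prescribed rows of a type to free rows.
Hence the expected mass on a nonexceptional pair is within $O(1)$ of a value depending only on $i,j$.

Call a free symbol \textit{bad} if one of its rows forms an exceptional pair with a near row.
Fix a nonexceptional pair $\{\alpha,\beta\}$.
The expected number of near pairs of rows that have these types and a bad member is $O(Qv^{-0.05})$.
Indeed, a third symbol must form an exceptional pair with $\alpha$ or $\beta$.
For a free symbol this has probability $O(v^{-0.05})$.
For a prescribed one, use the fact that two types are prescribed together in only $O(Q)$ devices.

Each quantity below is a sum of bounded terms, each depending on $O(1)$ free symbols, and each free symbol affects $O(1)$ terms.
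It therefore splits into $O(1)$ sums of independent terms.
Chernoff's inequality and a union bound give an outcome in which:
\begin{enumerate}
\item The mass on each nonexceptional pair is within $O(\sqrt{Q\log v})$ of its expectation.
\item Each pair of types carries $O(Q)$ near pairs of rows. On a nonexceptional pair, at most $C_1Q$ of these are adjacent, where $C_1$ depends only on $M,h,B$.
\item Each type has $\varrho+O(v)$ rows, counting a row with two types as half a row of each. At least $\varrho/4$ of them are free and idle.
\item Each nonexceptional pair carries $O(\log v)$ near pairs of rows with a bad member.
\end{enumerate}

Split the bad symbols into $O(1)$ sets, none containing two symbols with near rows.
Retype each set in turn by Lemma~\ref{lem.greedy}, taking the types of the near rows as given.
By 2) and 4) we may take $\lambda=\log v$.
Afterwards the only near rows on exceptional pairs are the rows $\bfa,\bfb$ of plugs.
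Each nonexceptional pair has gained or lost $O(\log v)$ near pairs of rows, and each type has an integer number $\varrho+O(v\log v)$ of rows.

To make this number exactly $\varrho$, list moves $\alpha\to\alpha'$ from types with a surplus to types of the same frame with a deficit.
Each type occurs in $O(v\log v)$ moves.
Perform each move by retyping a free idle row of type $\alpha$ that is near no row of a forbidden type.
A type is forbidden if it forms an exceptional pair with $\alpha'$, or if it has already been near the retyped row in $\sqrt Q$ moves involving $\alpha$, or in $\sqrt Q$ moves involving $\alpha'$.
Only $o(v)$ types are forbidden.
By 2) they rule out $o(Qv)$ rows, so by 3) a suitable row exists.
These moves change each pair by $O(\sqrt Q)$ near pairs of rows.

In the end, near rows share no type, and the only edges on exceptional pairs are the intended ones.
The mass on each nonexceptional pair is within $O(\sqrt{Q\log v})$ of a value depending only on $i,j$.

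\subsection{Balancing the masses}

For distinct types $\alpha,\beta$ of frames $i,j$, let $F(\alpha,\beta)$ be the mass on the pair minus $q\tau(\alpha,\beta)/J$.
Put $F(\alpha,\alpha)=0$.
Then $F$ vanishes on exceptional pairs.
We claim that its row and column sums are zero.

Consider the Parseval frames of Section~\ref{sec.seed}, which contain $JL$ copies of the present system.
The masses between types do not depend on the bases chosen in $\bbR^L$.
The total mass from the atoms of type $\alpha$ to frame $j$ is the sum of their squared norms, namely $s\gamma$.
The special vectors account for $sub_k^2$ of this.
If $i=j$, type $\alpha$ itself accounts for the sum of the fourth powers of its norms, which is $s(\gamma^2+(s-1)b_0^2)$.
Any other type $\beta$ accounts for
\begin{equation*}
\abs\zeta^2+Lq\tau(\alpha,\beta)+JLF(\alpha,\beta)=s^2b_k^2+JLF(\alpha,\beta),
\end{equation*}
since $LqEm^2=s^2$.
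The identities $Nb_1^2=\gamma=\gamma^2+(N-1)b_0^2$ now give $\sum_\beta F(\alpha,\beta)=0$.
The same argument applies to the columns.

The entries of $F$ on nonexceptional pairs are within $O(\sqrt{Q\log v})$ of a common value, and they sum to zero.
So $\max\abs F=O(\sqrt{Q\log v})=o(Q^{2/3})$.
Expand $F$ in the listed cycles, using $F/2$ when $i=j$ since pairs are then unordered.
Adjusting each valve by $o(1)$ cancels $F$ exactly.
Over the $J$ repetitions, every pair of distinct types now carries mass exactly $q\tau(\alpha,\beta)$.

\subsection{Forming the bundles}
\label{sec.bundling}

Fix a nonexceptional pair.
The legs matched in Lemma~\ref{lem.device}(b) already form bundles with masses in $\Lambda_k$.
Over the $J$ repetitions, the bundles of each mass number a multiple of $H2^\ell$.
Each class $t<\ell$ of a converter on our pair supplies $H2^\ell$ edges, half of value $\pm\xi_t$ and half of value $\pm\bar\xi_t$.
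The lists of converters may differ from one repetition to the next.

Call all other edges on the pair \textit{loose}.
Their values do not depend on the converters' lists, by Lemma~\ref{lem.device}(c).
They are real, except for the class-$1$ edges of plugs, which are closed under conjugation up to sign.
In one repetition they come in sets of $2^{\ell-1}$ edges with equal values up to sign, and each adjacent pair of rows gives at most six such sets.
Over all repetitions they therefore split into at most $7C_1Q$ \textit{packets}.
A packet consists of $H2^\ell$ edges, half of value $\pm a$ and half of value $\pm\bar a$, for some $\abs a\leq1$.

Take $n_1\geq8C_1/c_1$.
Then each packet can be given its own large class in some converter on the pair.
By~\eqref{eq.net}, choose that $\xi_t$ in quadrature with $a$, with $\abs{\xi_t}^2\leq\eta$ and $\abs a^2+\abs{\xi_t}^2\in\Lambda_k$.
Bundle the packet with the class.
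Set the unused large classes to $0$.

Number the converters on the pair, over all repetitions, by $e=1,\dotsc,e_*$.
Let $c_e$ be $c$ minus the mass of the large classes of converter $e$, so that $2\tau_k\leq c_e\leq c$.
The total mass on the pair is $q\tau_k$, and $H2^\ell$ divides $q$.
The bundles formed so far have total mass in $H2^\ell\tau_k\bbZ$.
Hence $\sum_ec_e\in\tau_k\bbZ$.

Let $y_e\in[0,\tau_k)$ be congruent to $c_1+\dotsb+c_e$ modulo $\tau_k$, where these $c_e$ are the numbers just defined.
Then $y_0=y_{e_*}=0$.
In converter $e$, give one small class a real value of mass $y_e$, and another an imaginary value of mass $\tau_k-y_{e-1}$.
Bundle the first with the imaginary class of converter $e+1$, cyclically.
The mass that remains to be assigned in converter $e$ is a multiple of $\tau_k$ in $[0,c]$.
Since $n_2\tau_k\geq c$, it can be supplied by giving each other small class mass $\tau_k$ or $0$.
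The edges of those classes form bundles on their own.

Every edge now lies in a bundle of mass $\nu\tau(\alpha,\beta)$ for some $\nu\in\calN$, which we take as its width.
The widths on each pair sum to $q$, because the masses sum to $q\tau(\alpha,\beta)$.
So Lemma~\ref{lem.flat} applies.

\subsection{Proof of Theorem~\ref{thm.main}}

Each type now has $s$ mutually orthogonal atoms: $m-r$ bulk atoms in each group, and $wr$ seed atoms.
Take a Hadamard matrix of order $m$ of the form $\mathbf H_R\otimes\mathbf H'$.
Here $\mathbf H_R$ is the character table of $\bbF_2^{\log_2R}$, and $\mathbf H'$ has an all-ones column.
Reserve $r$ of its columns, including the $R$ columns $\chi\otimes\mathbf 1$.
Take also a Hadamard matrix of order $w$ with an all-ones column; one exists because $w$ is a product of Hadamard orders.

Mix the atoms of each type by the following $s\times s$ orthogonal matrix.
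A bulk atom gets an unreserved column, divided by $\sqrt m$ and supported on its group.
A seed atom gets the tensor product of a column of order $w$ and a reserved column, divided by $\sqrt s$.
The extra atom associated with the character $\chi$ gets $\mathbf 1\otimes\chi\otimes\mathbf 1$, divided by $\sqrt s$.
Together with the special vectors, this gives $M$ Parseval frames of $N$ vectors for $\bbC^D$.
We check their inner products.

Within a type, the Gram matrix is $\gamma'\bfI+b_0\,\mathbf J\otimes\mathbf T\otimes\mathbf J$, where $\mathbf J$ denotes an all-ones matrix.
Its diagonal entries are $\gamma$ and its other entries are $\pm b_0$.

Two special vectors have the correct inner product by construction.
A special vector meets only the main atom of each type.
Its inner product with any vector of that type therefore has mass $sb_k^2/s=b_k^2$.

Finally, take vectors of distinct types $\alpha,\beta$.
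By Lemma~\ref{lem.flat}(b), their bulk atoms contribute at most two terms, which are in quadrature and have total mass
\begin{equation*}
\frac{\tau(\alpha,\beta)}{Em^2}=b_k^2-\frac{\abs\zeta^2}{s^2}.
\end{equation*}
If the pair is nonexceptional, there is no other contribution.
If it is exceptional, the bulk contributes a single term, and the seed contributes $\pm\zeta/s$ in quadrature with it.
Either way the inner product has modulus $b_k$.
Dividing all vectors by $\sqrt\gamma$ gives an $\MUETF(D,N,M)$.
\qed

\section{Conclusions and Future Work}

Theorem~\ref{thm.main} shows that when $D/N$ is bounded away from $0$ and $1$, large complex MUETFs are subject to no arithmetic restriction, whatever the fixed number $M$ of frames.
The divisibility conditions satisfied by the examples from designs reflect those constructions.

The theorem has clear limits.
Our $N_0$ is enormous, so we obtain no small examples.
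The proof uses complex phases in an essential way and says nothing about real MUETFs.
It also does not treat $D/N\to0$ or $D/N\to1$, where genuine obstructions exist~\cite{FickusJM26}.
Finally, the largest possible $M$ tends to infinity in our range, while the upper bound of~\cite{FickusMayo} is linear in $N$.
Determining its true order of growth remains open.

\end{document}
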